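# SURFACE AND EDGE EXPONENTS FOR ORIENTED PERCOLATION ABOVE FOUR DIMENSIONS

Claude

*Autonomous unpublished manuscript*

Abstract. We consider sufficiently spread-out oriented percolation in $d>4$ space dimensions, confined to the region above a Lipschitz graph. We show that the positive harmonic function of the region gives a weight function for the critical two-point function, uniformly in time. This determines the mean size, the survival probability and the volume tail of the critical cluster up to constant factors, uniformly in the starting point. We then find the percolation probability and the susceptibility near the critical point. In particular, the percolation probability vanishes with exponent $3/2$ at an absorbing wall, and with exponent $1+\pi/(2\alpha)$ at the edge of a wedge of angle $\alpha$, as predicted in the physics literature. The proof combines a lace expansion with barrier functions and uses no symmetry of the region.

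## 1. Introduction

The critical behavior of spread-out oriented percolation on $\mathbb Z^d\times\mathbb Z_+$ is by now well understood for $d>4$. Let $\xi_n$ be the set of sites reached at time $n$ from the origin, $\theta(p)$ the percolation probability, and $\chi(p)$ the expected cluster size. By the work of Nguyen and Yang [NY93], van der Hofstad and Slade [HS03], and van der Hofstad, den Hollander and Slade [HHS07], combined with [AN84] and [BA91],

$$E_{p_c}|\xi_n|\asymp1,\qquad P_{p_c}[\xi_n\ne\emptyset]\asymp n^{-1},\qquad \theta(p_c+\varepsilon)\asymp\varepsilon,\qquad \chi(p_c-\varepsilon)\asymp\varepsilon^{-1}.$$

Here $\asymp$ means that the ratio of the two sides lies between positive constants.

This theory does not cover systems with a boundary, where new exponents are expected. Janssen, Schaub and Schmittmann [JSS88] studied an absorbing wall by field-theoretic methods. Above four dimensions the prediction is that the order parameter at the wall is of order $(p-p_c)^{3/2}$. Following Cardy's treatment of equilibrium systems [Cy83], Fröjdh, Howard and Lauritsen [FHL98] considered a wedge of angle $\alpha$ and obtained the mean-field exponent $1+\pi/(2\alpha)$ at its edge. See [FHL01] for a survey. To our knowledge neither prediction has been proved. The bulk results rest on Fourier analysis, which needs translation invariance. Correlation inequalities remain available, but they lose a constant factor at each use, and such losses accumulate over scales and change the exponent.

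Our aim is to prove both predictions, as special cases of estimates which hold above every Lipschitz graph. We first show that the critical cluster conserves, in the mean and up to constants, the mass weighted by the positive harmonic function of the region. The lace expansion of the confined model is controlled in this weighted norm, by induction on time. In the second part of the paper we deduce the critical and near-critical estimates. The main additional step is a lower bound on the probability of surviving forever inside the region.

Section 2 contains the results and some examples. Section 3 provides the expansion, and the weight function is treated in Section 4. The critical and the near-critical estimates are proved in Sections 5 and 6. The barrier functions are constructed in an appendix.

## 2. Statement of the main results

Fix $d>4$. For an integer $L\ge1$ we work on the lattice $\mathbb L=L^{-1}\mathbb Z^d$, so that bonds have length of order one, and we put $\lambda=L^{-d}$. Let $D$ be the uniform distribution on $\{z\in\mathbb L:0<\|z\|_\infty\le1\}$. Under $P_p$ the bonds from $(x,n)$ to $(y,n+1)$ are open independently with probabilities $pD(y-x)$. Paths are always directed forward in time, and they may have length zero. Let $\tau_{p,n}(z)$ be the probability of an open path from $(0,0)$ to $(z,n)$, and let $p_c$ be the percolation threshold. We omit the index $p$ when $p=p_c$.

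We use the following facts on the unconfined model. The bounds (2.1) and the central limit theorem come from Theorem 1.1 of [HS03] and the induction [HS02] behind it; see also Proposition 2.1 of [HSa04]. The bounds (2.2) are from [HHS07] and from [NY93], [AN84].

**Theorem 2.1 (van der Hofstad, den Hollander, Slade; Nguyen, Yang):** *There is $K=K(d)\geq 1$ such that, for all large $L$ and all $n\ge1$,*

$$\|\tau_n\|_1\le K,\qquad \sum_z|z|^2\tau_n(z)\le Kn,\qquad \|\tau_n\|_\infty\le K\lambda n^{-d/2}.\tag{2.1}$$

*The law of $z/\sqrt n$ under $\tau_n/\|\tau_n\|_1$ converges to a non-degenerate, centered, isotropic Gaussian law. Moreover, for some $C=C(d,L)$,*

$$P[\xi_n\neq\emptyset]\le C/n,\qquad \chi(p):=\sum_{n\ge0}\|\tau_{p,n}\|_1\le C/(p_c-p)\quad\text{for }p<p_c.\tag{2.2}$$

Now let $e\in\mathbb R^d$ be a unit vector, and write $x^\perp=x-(x\cdot e)e$. For $\kappa\ge1$, a *$\kappa$-Lipschitz epigraph* is a set

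$$\Omega=\{x\in\mathbb R^d: x\cdot e>\varphi(x^\perp)\},$$

where $\varphi$ has Lipschitz constant at most $\kappa$. Up to a constant factor there is exactly one positive harmonic function $u$ on $\Omega$ which vanishes continuously on $\partial\Omega$; see [GS11]. For $x\in\overline\Omega$ and $t\ge1$ put

$$\varrho(x)=u(x+e),\qquad \delta(x)=1+\operatorname{dist}(x,\partial\Omega),\qquad S(x,t)=\frac{u(x+e)}{u(x+\sqrt t\,e)}.$$

We note that $S(x,t)$ is comparable to the probability that Brownian motion started at $x+e$ stays in $\Omega$ up to time $t$ [GS11].

Let $V=\overline\Omega\cap\mathbb L$. A path is *confined* if all its vertices lie in $V\times\mathbb Z_+$. For $x\in V$, let $\xi^x_n$ be the set of those $y$ for which a confined open path joins $(x,0)$ to $(y,n)$, and put $|\mathcal C^x|=\sum_{n\ge0}|\xi_n^x|$. At $p=p_c$ we define

$$\tau_n^\Omega(x,y)=P[y\in\xi_n^x],\qquad T_nf(x)=\sum_{y\in V}\tau_n^\Omega(x,y)f(y).$$

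In the next three theorems, $\Omega$ is any $\kappa$-Lipschitz epigraph and $L\ge L_0(d,\kappa)$. The constants implied by $\asymp$ depend only on $d$, $\kappa$ and $L$.

**Theorem 2.2:** *We have $T_n\varrho(x)\asymp\varrho(x)$ for all $x\in V$ and $n\ge0$.*

Thus $\varrho$ is a *weight function* in the sense of Schied [Sc99], but with constants which do not depend on the time horizon. As in [Sc99], conjugation with the weight turns unbounded coefficients into bounded ones.

**Examples: (i) Absorbing wall:** If $\Omega=\{x\cdot e>0\}$, then $u(x)=x\cdot e$ and $S(x,t)\asymp1\wedge(\delta(x)/\sqrt t)$. The wall may have any orientation relative to the lattice.

**(ii) Wedges:** Let $(r,\phi)$ be polar coordinates in a plane, and let $\Omega=\{|\phi|<\alpha/2\}\times\mathbb R^{d-2}$ with $0<\alpha<2\pi$. Then $u=r^{\pi/\alpha}\cos(\pi\phi/\alpha)$, and $S(x,t)=t^{-\pi/(2\alpha)}$ on the edge.

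**(iii) Cones:** If the epigraph $\Omega$ is a cone with vertex $0$, then $u$ is homogeneous of some degree $\gamma>0$, and $S(0,t)=t^{-\gamma/2}$. Here $\gamma(\gamma+d-2)$ is the principal Dirichlet eigenvalue of the spherical cross-section. For an orthant, $\gamma=d$.

We next describe the critical cluster.

**Theorem 2.3:** *At $p=p_c$, for all $x\in V$ and $n\ge1$,*

$$E|\xi_n^x|\asymp S(x,n),\qquad P[\xi_n^x\ne\emptyset]\asymp\frac{S(x,n)}n,\qquad P\big[|\mathcal C^x|\ge n^2\big]\asymp\frac{S(x,n)}n.$$

The closest earlier results concern unoriented high-dimensional percolation in a coordinate half-space. There Chatterjee and Hanson [CH20] found the one-arm, two-point and volume exponents, and Panis and Schapira [PS25] obtained uniform bounds on the two-point function. These papers do not treat oriented models or wedges.

Away from the critical point, the time $n$ is replaced by the correlation time $1/|p-p_c|$.

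**Theorem 2.4:** *There is $\varepsilon_0=\varepsilon_0(d,\kappa,L)>0$ such that, for all $x\in V$ and $0<\varepsilon\le\varepsilon_0$,*

$$P_{p_c+\varepsilon}\big[|\mathcal C^x|=\infty\big]\asymp\varepsilon\,S(x,1/\varepsilon),\qquad E_{p_c-\varepsilon}|\mathcal C^x|\asymp\sum_{1\le n\le1/\varepsilon}S(x,n).$$

**Corollary 2.5:** *Suppose that $\Omega$ is a cone as in Example (iii). Then*

$$E|\xi_n^0|\asymp n^{-\gamma/2},\qquad P[\xi_n^0\neq\emptyset]\asymp n^{-1-\gamma/2},\qquad P\big[|\mathcal C^0|\ge k\big]\asymp k^{-1/2-\gamma/4},$$

*and*

$$P_{p_c+\varepsilon}\big[|\mathcal C^0|=\infty\big]\asymp\varepsilon^{1+\gamma/2}.$$

*The order of $E_{p_c-\varepsilon}|\mathcal C^0|$ is $\varepsilon^{\gamma/2-1}$ if $\gamma<2$, $\log(1/\varepsilon)$ if $\gamma=2$, and $1$ if $\gamma>2$.*

The cases $\gamma=1$ and $\gamma=\pi/\alpha$ are the predictions described in the introduction.

**Remark:** (i) By time reversal, $P_p[|\mathcal C^x|=\infty]$ is also the density at $x$ of the upper stationary state of the confined model. Near a wall this profile is therefore of order $\varepsilon\,(1\wedge\delta(x)\sqrt\varepsilon)$.

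(ii) We do not prove convergence of the ratios in Theorems 2.3 and 2.4, and our lower bound on $L$ depends on $\kappa$.

## 3. Preliminary remarks on the lace expansion

From now on $c,C$ denote positive constants depending only on $d$, $\kappa$ and any displayed subscripts. In particular, only $c_L,C_L$ may depend on $L$. We take $L$ as large as needed, depending on $d$ and $\kappa$. Balls $B(x,r)$ are closed and refer to the space coordinate.

We use the Harris and BK inequalities and Russo's formula freely; see [Gr99]. Recall that $\tau_{m+n}\le\tau_m*\tau_n$. This implies $\|\tau_n\|_1\ge1$, since otherwise the process would die out for some $p>p_c$. In particular, $1\le p_c\le K$.

**Lemma 3.1:** *(i) Let $\mathcal P_1,\dots,\mathcal P_q$ be finite ordered families of paths, and let $\omega_i\in\mathcal P_i$. Condition on $\omega_i$ being the first open path of $\mathcal P_i$ for every $i$. This does not raise the probability of an increasing event depending only on bonds outside $\omega_1\cup\dots\cup\omega_q$.*

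*(ii) If $\mathcal P$ is a finite family of paths of length $n$ and $p'\le p$, then*

$$P_p[\text{some path of }\mathcal P\text{ is open}]\le(p/p')^nP_{p'}[\text{some path of }\mathcal P\text{ is open}].$$

**Proof:** In (i), once the $\omega_i$ are open, the condition is a decreasing event of the other bonds, and Harris' inequality applies. For (ii), retain each open bond independently with probability $p'/p$, and consider the first open path. □

The lace expansion for oriented percolation goes back to [NY93], and diagrammatic bounds without translation invariance are given in [Sa07]. We derive the version we need by Möbius inversion [Ro64].

For space-time vertices write $\mathbf x\le\mathbf y$ if a confined open path leads from $\mathbf x$ to $\mathbf y$. Let $\mu^\Omega$ be the Möbius function of this random partial order, so that

$$\sum_{\mathbf w\ge\mathbf x}\mu^\Omega(\mathbf w,\mathbf y)=1_{\{\mathbf x=\mathbf y\}}.$$

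The number $\mu^\Omega(\mathbf w,\mathbf y)$ is determined by the confined open paths from $\mathbf w$ to $\mathbf y$. It is therefore independent of the event $\{\mathbf x\le\mathbf w\}$. For $m\ge1$ put

$$\pi_m^\Omega(x,y)=-E\,\mu^\Omega\big((x,0),(y,m)\big),$$

and let $\Pi_m$ be the operator with this kernel. Taking expectations gives

$$T_n=\sum_{m=1}^nT_{n-m}\Pi_m\quad(n\ge1),\qquad \Pi_1=p_cQ,\qquad Qf(x):=\sum_{y\in V}D(y-x)f(y).\tag{3.1}$$

Summing over $n$ we get, for every function $f$ on $V$,

$$f=T_nf+\sum_{t=0}^{n-1}T_tg_{n-t},\qquad\text{where } g_k:=f-\sum_{m=1}^k\Pi_mf.\tag{3.2}$$

Everything so far, as well as the next two lemmas, also applies to the unconfined model. In that case we drop the superscript, write $\pi_m(y-x)$ for the kernel, and put $\bar\pi_m=\sum_z\pi_m(z)$. The function $\pi_m$ has the symmetries of the lattice.

Suppose that $\mathbf x$ has time $0$ and $\mathbf y$ has time $m\ge2$. Consider tuples $(\mathbf z_1,\mathbf x_1,\dots,\mathbf z_{N-1},\mathbf x_{N-1},\mathbf x_N)$ with $N\ge2$, $\mathbf z_1=\mathbf x$, $\mathbf x_N=\mathbf y$, $\mathbf z_j\neq\mathbf x_j$, and $\mathbf x_1$ at time $1$. Let $\mathcal N^\Omega(\mathbf x,\mathbf y)$ be the number of such tuples for which the *main line*

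$$\mathbf z_1\to\mathbf x_1\to\mathbf z_2\to\dots\to\mathbf z_{N-1}\to\mathbf x_{N-1}\to\mathbf x_N$$

and the *arcs* $\mathbf z_j\to\mathbf x_{j+1}$, $1\le j<N$, are realized by bond-disjoint confined open paths.

**Lemma 3.2:** $|\mu^\Omega(\mathbf x,\mathbf y)|\le\mathcal N^\Omega(\mathbf x,\mathbf y)$.

**Proof:** We use an inclusion-exclusion recursion of Mayer–Vietoris type; cf. [Sd09]. We may assume $\mathbf x\le\mathbf y$. Restrict the order to the finitely many vertices above $\mathbf x$ with time at most $m$, and enumerate them. Write $[\mathbf w)=\{\mathbf v:\mathbf v\ge\mathbf w\}$. For an upward closed set $U$ let $\nu_U=\sum_{\mathbf w\in U}\mu^\Omega(\mathbf w,\cdot)$, so that $\nu_{[\mathbf w)}=1_{\{\mathbf w\}}$.

If $\mathbf w$ is minimal in $U$, put

$$U^{\mathbf w}=[\mathbf w)\cap\bigcup_{\mathbf w'}[\mathbf w'),$$

where $\mathbf w'$ runs through the minimal elements of $U$ enumerated before $\mathbf w$. This set is upward closed and does not contain $\mathbf w$. The sets $[\mathbf w)\setminus U^{\mathbf w}$ partition $U$, and hence

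$$\nu_U=\sum_{\mathbf w\text{ minimal in }U}\big(1_{\{\mathbf w\}}-\nu_{U^{\mathbf w}}\big).$$

Now $\mu^\Omega(\mathbf x,\mathbf y)=-\nu_{U_1}(\mathbf y)$ with $U_1=[\mathbf x)\setminus\{\mathbf x\}$. By iteration, $|\mu^\Omega(\mathbf x,\mathbf y)|$ is at most the number of sequences $\mathbf x=\mathbf x_0,\mathbf x_1,\dots,\mathbf x_N=\mathbf y$ in which $\mathbf x_j$ is minimal in $U_j$ and $U_{j+1}=U_j^{\mathbf x_j}$. In such a sequence $\mathbf x_1$ has time $1$, so $N\ge2$.

Fix such a sequence and $1\le j<N$. There is a minimal element $\mathbf w\neq\mathbf x_j$ of $U_j$, enumerated before $\mathbf x_j$, with $\mathbf x_{j-1}\le\mathbf w\le\mathbf x_{j+1}$. Let $\omega_j'$ be a confined open path from $\mathbf x_{j-1}$ through $\mathbf w$ to $\mathbf x_{j+1}$. Its only vertex in $[\mathbf x_j)$ is $\mathbf x_{j+1}$. Indeed, such a vertex before $\mathbf w$ would contradict the minimality of $\mathbf w$. Such a vertex after $\mathbf w$ belongs to $U_{j+1}$, in which $\mathbf x_{j+1}$ is minimal.

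For $1\le j\le N$ choose a confined open path $\omega_j$ from $\mathbf x_{j-1}$ to $\mathbf x_j$. All bonds of $\omega_j$ and $\omega'_j$ start in $[\mathbf x_{j-1})\setminus[\mathbf x_j)$, and these sets are disjoint for different $j$. Let $\mathbf z_j$ be the last common vertex of $\omega_j$ and $\omega_j'$. Then $\mathbf z_j\ne\mathbf x_j$ and $\mathbf z_1=\mathbf x$. The $\omega_j$ form the main line, and the parts of the $\omega_j'$ after $\mathbf z_j$ form the arcs. □

**Lemma 3.3:** *Let $m\ge2$ and $H\ge1$, and let $h>0$ satisfy $T_th\le Hh$ for all $t<m$. If $\lambda H^2\le c$, then*

$$\sum_yE\,\mathcal N^\Omega\big((x,0),(y,m)\big)\,h(y)\le CH^2\lambda\,m^{-d/2}h(x).$$

**Proof:** Fix $N$. Let $a_1,b_1,\dots,a_{N-1},b_{N-1}$ be the successive lengths of the segments of the main line. Then $a_1=1$, $a_j\ge1$, and the lengths add up to $m$, so each is less than $m$. With $a_N=0$, the $j$-th arc has length $\ell_j=a_j+b_j+a_{j+1}$.

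Apply the BK inequality, bound the arcs in the supremum norm by (2.1), and sum over the positions along the main line. The contribution of $N$ is at most

$$h(x)\,H^{2N-2}(K\lambda)^{N-1}\sum_{a,b}\prod_{j<N}\ell_j^{-d/2}.$$

Some arc $i$ has $\ell_i\ge m/N$. The factor with index $j<i$ is summed over $(b_j,a_{j+1})$, and the factor with index $j>i$ over $(a_j,b_j)$. Each of these sums is at most $\sum_\ell\ell^{1-d/2}<\infty$. The remaining variable $b_i$ is determined by $m$. So the contribution of $N$ is at most

$$h(x)\,(CH^2\lambda)^{N-1}N^{1+d/2}m^{-d/2}.\tag{3.8a}$$

Now sum over $N\ge2$. □

For the unconfined model we can take $h=1$ and $H=K$. Thus

$$\|\pi_m\|_1\le\sum_zE\,\mathcal N\big((0,0),(z,m)\big)\le C\lambda m^{-d/2}\qquad(m\ge2).\tag{3.3}$$

By (3.1), $\sum_n\|\tau_n\|_1s^n=(1-\sum_m\bar\pi_ms^m)^{-1}$ for $0<s<1$. The left side diverges as $s\uparrow1$, and so

$$p_c+\sum_{m\ge2}\bar\pi_m=1.\tag{3.4}$$

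Hence $f=1$ gives $|g_k|\le C\lambda k^{-3/2}$ in (3.2). It follows that $\|\tau_n\|_1\le3/2$ for all $n$.

Bounds on all spatial moments of $\tau_n$ are known [SS19]. We need a maximal version which is uniform in $L$.

**Lemma 3.4:** *Let $\tau_n^{>r}(z)$ be the probability that some open path from $(0,0)$ to $(z,n)$ leaves $B(0,r)$. Then $\|\tau_n^{>r}\|_1\le C_q(\sqrt n/r)^q$ for all $q,r>0$.*

**Proof:** For even $q$ let $\sigma_q(n)=\sum_zz_1^q\tau_n(z)$. We claim that $\sigma_q(n)\le C_qn^{q/2}$ when $n$ is a power of two. For $q\le2$ this is (2.1). For $q\ge4$, the inequality $\tau_{2n}\le\tau_n*\tau_n$, symmetry, and induction on $q$ give

$$\sigma_q(2n)\le3\sigma_q(n)+C_qn^{q/2}.$$

The claim follows because $3<2^{q/2}$.

Since $\|\tau_n\|_1\le K$, it suffices to prove the lemma for even $q\ge6$. Suppose a path of length $n$ leaves $B(0,r)$. By binary expansion of the exit time, its displacement over some interval $[i2^k,(i+1)2^k]\subset[0,n]$ exceeds $\frac r7(2^k/n)^{1/4}$. Therefore

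$$\|\tau_n^{>r}\|_1\le C_q\sum_{2^k\le n}\frac n{2^k}\cdot\frac{2^{kq/2}}{r^q}\Big(\frac n{2^k}\Big)^{q/4}\le C_q\Big(\frac{\sqrt n}r\Big)^q.\qquad\square$$

The next lemma says that a coefficient of short duration does not feel a distant boundary.

**Lemma 3.5:** *Let $m\ge2$, $r\ge m^{4/7}$, $x\in V$ and $q>0$. Then*

$$\sum_{|z|>r}|\pi_m(z)|+\sum_{|y-x|>r}|\pi_m^\Omega(x,y)|\le C_q\sqrt\lambda\,r^{-q}.$$

*If $B(x,r)\subset\Omega$, the same bound holds for $\sum_{y\in V}|\pi_m^\Omega(x,y)-\pi_m(y-x)|$.*

**Proof:** Let $Z=\sum_y\mathcal N((x,0),(y,m))$. Let $F$ be the event that some open path of length at most $m$ from $(x,0)$ leaves $B(x,r)$. If $F$ fails and $B(x,r)\subset\Omega$, then $\mu^\Omega((x,0),(y,m))=\mu((x,0),(y,m))$ for all $y\in V$. As $\mathcal N^\Omega\le\mathcal N$, both quantities in the lemma are at most $2E[Z;F]$. We have $EZ\le C\lambda$. By taking a geometric mean, it is enough to show that $E[Z;F]\le C_qr^{-q}$ for every $q$.

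Suppose that $F$ occurs, and consider a tuple counted by $Z$ together with its $3N-3$ disjoint paths. There are two cases.

In the first case one of these paths moves further than $r/(4N)$ from its starting point. In the proof of Lemma 3.3 the corresponding factor is then replaced by a function whose $\ell^1$ and $\ell^\infty$ norms are at most $C_q(4N\sqrt m/r)^q$. This multiplies the bound (3.8a) by at most $C_q(4N\sqrt m/r)^q\,m^{d/2}\lambda^{-1}$. Summing over the choice of the path and over $N\ge2$ gives $C_q(\sqrt m/r)^q$.

In the second case all the paths lie in $B(x,r/2)$. Follow a path realizing $F$ from its last visit to their union before it exits $B(x,r)$. We obtain a further open path, bond-disjoint from the others, with length at most $m$ and displacement more than $r/2$. It has at most $Cmr^d\lambda^{-1}$ possible starting vertices. By the BK inequality, (3.3) and Lemma 3.4, this case contributes at most

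$$C\lambda\cdot mr^d\lambda^{-1}\cdot C_q\,m(\sqrt m/r)^q.$$

Since $\sqrt m/r\le r^{-1/8}$ and $q$ is arbitrary, the proof is complete. □

Splitting the sum at $|z|=m^{4/7}$, and using that $\pi_m(z)=0$ for $|z|>\sqrt d\,m$, we obtain

$$\sum_z|z|^2|\pi_m(z)|\le C\sqrt\lambda\,m^{-19/14},\qquad\sum_z|z|^3|\pi_m(z)|\le C\sqrt\lambda\,m^{-11/14}\qquad(m\ge2).\tag{3.5}$$

## 4. Proof of Theorem 2.2

For random walks in cones, it is a known technique to correct $u$ so as to obtain super- and submartingales; see [Va99], [DW24]. In Lemma 7.2 below we construct such corrections $f_+$ and $f_-$. They are smooth near $\overline\Omega$ and satisfy

$$|\nabla^jf_\pm|\le C\varrho\,\delta^{-j}\quad(0\le j\le3),\qquad|\Delta f_\pm|\le C\varrho\,\delta^{-5/2}\qquad\text{on }\overline\Omega,\tag{4.1}$$

$$f_+\ge c\varrho\ \text{ on }\overline\Omega,\qquad f_-\ge\varrho/2\ \text{ where }\delta\ge C_0,\tag{4.2}$$

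$$\pm(f_\pm-Qf_\pm)\ge c\varrho\,\delta^{-5/2}\qquad\text{on }V.\tag{4.3}$$

The margin in (4.3) will absorb the interaction terms.

**Lemma 4.1:** *Let $k\ge1$ and $H\geq 1$, and suppose that $T_t\varrho\le H\varrho$ for all $t<k$. Let $g_k^\pm$ be the function $g_k$ in (3.2) for $f=f_\pm$. If $L\ge L_1(d,\kappa,H)$, then*

$$\pm g_k^\pm\ge-C\lambda k^{-3/2}\varrho.$$

**Proof:** Write $f=f_\pm$. By (3.4),

$$g_k=p_c(f-Qf)+\sum_{m=2}^k(\bar\pi_mf-\Pi_mf)+f\sum_{m>k}\bar\pi_m.$$

By (3.3), the last term is at most $C\lambda k^{-3/2}\varrho$ in absolute value. In view of (4.3) it suffices to prove that

$$\sum_{m=2}^k|\Pi_mf-\bar\pi_mf|\le C_H\sqrt\lambda\,\varrho\,\delta^{-5/2}.\tag{4.4}$$

Fix $x\in V$, and write $\delta=\delta(x)$ and $\varrho=\varrho(x)$. By Lemmas 3.2 and 3.3 and by (3.3), the $m$-th term is at most $C_H\lambda m^{-5/2}\varrho$. This proves (4.4) when $\delta$ is bounded by an absolute constant. For every $\delta$, it also takes care of the terms with $m>\delta^{5/3}$.

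So let $\delta$ be large and $m\le\delta^{5/3}$. Then $r:=\delta/4\ge m^{4/7}$ and $B(x,r)\subset\Omega$. By (7.4), $|f(y)|\le C\delta^{C}\varrho$ for all $y\in V$ with $|y-x|\le\sqrt d\,m$. Hence Lemma 3.5, with $q$ large, gives

$$\Pi_mf(x)-\bar\pi_mf(x)=\sum_{|z|\le r}\pi_m(z)\big(f(x+z)-f(x)\big)+O\big(\sqrt\lambda\,\varrho\,\delta^{-5}\big).$$

Expand $f$ to second order. By lattice symmetry the linear term vanishes, and the quadratic term equals

$$\frac1{2d}\,\Delta f(x)\sum_{|z|\le r}|z|^2\pi_m(z).$$

On $B(x,r)$ we have $|\nabla^3f|\le C\varrho\delta^{-3}$, by (4.1) and Harnack's inequality. Thus (3.5) bounds the $m$-th term by

$$C\sqrt\lambda\,\varrho\,\big(\delta^{-5/2}m^{-19/14}+\delta^{-3}m^{-11/14}+\delta^{-5}\big).$$

The sum over $m\le\delta^{5/3}$ is at most $C\sqrt\lambda\,\varrho\,(\delta^{-5/2}+\delta^{-3+5/14})$, and (4.4) follows. □

**Proof of Theorem 2.2:** Choose $C_1\ge1$ with $C_1^{-1}\varrho\le f_+\le C_1\varrho$, and put $H=2C_1^2$. Suppose that $T_t\varrho\le H\varrho$ for all $t<n$; this is true for $n=1$. Since the $T_t$ are positive operators, (3.2) and Lemma 4.1 yield

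$$\pm(f_\pm-T_nf_\pm)\ge-C\lambda\sum_{t<n}(n-t)^{-3/2}\,T_t\varrho\ge-CH\lambda\varrho.\tag{4.5}$$

Therefore $T_n\varrho\le C_1(C_1+CH\lambda)\varrho\le H\varrho$ for large $L$. By induction, the upper bound and (4.5) hold for all $n$.

Where $\delta\ge C_0$, (4.1), (4.2) and (4.5) give $CT_n\varrho\ge T_nf_-\ge\varrho/4$.

For the remaining points, fix $z$ with $D(z)>0$ in the cone $\Gamma$ of (7.1). There is $j\le C_L$ such that $\delta(x+jz)\ge C_0$ for all $x\in V$. For $i\le j$ the straight path from $(x,0)$ to $(x+iz,i)$ is confined and is open with probability at least $c_L$. Moreover, $\varrho(x+iz)\ge c_L\varrho(x)$ by (7.4). Following this path for $n\wedge j$ steps gives $T_n\varrho(x)\ge c_L\varrho(x)$ for all $n$. □

## 5. The critical cluster

In this section we prove Theorem 2.3. By (7.3), $S(x,\cdot)$ is decreasing and

$$S(x,s)\le(t/s)^{\nu/2}S(x,t)\qquad(1\le s\le t),\tag{5.1}$$

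where $\nu=\nu(d,\kappa)$. The main step is the following.

**Proposition 5.1:** *There is $\eta_L>0$ such that, for all $x\in V$ and $n\ge1$,*

$$c_LS(x,n)\le\sum_{y:\ \delta(y)\ge\eta_L\sqrt n}\tau_n^\Omega(x,y)\le E|\xi_n^x|\le CS(x,n).$$

**Proof:** Fix $x$ and $q=2\nu+2$, and put

$$w_n(y)=(1+|y-x|/\sqrt n)^q,\qquad M_n=T_nw_n(x)/S(x,n).$$

For $R\ge2$ and $0<\eta<1$ let

$$\mathcal B_n=\{y\in V:\ |y-x|>R\sqrt n\ \text{ or }\ \delta(y)<\eta\sqrt n\}.$$

We claim that for each $\zeta>0$ there are $J\geq2$, $R$ and $\eta$ such that

$$T_n(1_{\mathcal B_n}w_n)(x)\le\zeta M_k\,S(x,n)\qquad\text{for } n\ge J,\ k=\lfloor n/J\rfloor.\tag{5.2}$$

The left side is at most $\sum_z\tau_k^\Omega(x,z)I(z)$, where

$$I(z)=\sum_{y\in\mathcal B_n}\tau_{n-k}(y-z)w_n(y).$$

If $|z-x|\ge\sqrt n$, Lemma 3.4 gives

$$I(z)\le C(|z-x|/\sqrt n)^q\le CJ^{-q/2}w_k(z).$$

Now let $|z-x|<\sqrt n$. The points with $|y-x|>R\sqrt n$ contribute at most $C/R$ to $I(z)$, again by Lemma 3.4. The other points of $\mathcal B_n$ exist only if $\eta\sqrt n>1$. They lie within distance $\eta\sqrt n$ of a Lipschitz graph, so there are at most $C\lambda^{-1}R^{d-1}\eta n^{d/2}$ of them. By (2.1) they contribute at most $CR^{q+d-1}\eta$.

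For any given $J$ we can therefore choose $R$, and then $\eta$, so that $I\le CJ^{-q/2}w_k$ everywhere. By (5.1), the left side of (5.2) is then at most $CJ^{(\nu-q)/2}M_kS(x,n)$. Taking $J$ large proves the claim.

For $y\notin\mathcal B_n$, Lemma 7.1 gives $\varrho(y)\ge c_{R,\eta}\,u(x+\sqrt n\,e)$. So Theorem 2.2 implies

$$T_n(1_{\mathcal B_n^c}w_n)(x)\le C_{R,\eta}S(x,n).$$

With $\zeta=1/2$ we obtain $M_n\le C+M_{\lfloor n/J\rfloor}/2$ for $n\ge J$. Since $M_n\le C$ for $n<J$, it follows that $\sup_nM_n\le C$. This proves the upper bound.

By (7.4), $\varrho(y)\le Cu(x+\sqrt n\,e)\,w_n(y)^{1/2}$. Theorem 2.2 and the Cauchy–Schwarz inequality now give

$$c_LS(x,n)\le T_n\big(w_n^{1/2}\big)(x)\le\big(E|\xi_n^x|\cdot M_nS(x,n)\big)^{1/2}.$$

Hence $E|\xi_n^x|\ge c_LS(x,n)$. Finally, apply (5.2) with $\zeta$ so small that $\mathcal B_n$ carries at most half of this mass. We may take $\eta_L=\eta\wedge J^{-1/2}$, for which the restriction on $y$ is void when $n<J$. □

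**Lemma 5.2:** *For integers $q,n\ge1$ we have $E|\xi_n^x|^q\le C_qn^{q-1}E|\xi_n^x|$.*

**Proof:** Write

$$E|\xi_n^x|^{q+1}=\sum_{y_1,\dots,y_q}E\big[|\xi_n^x|;\ y_1,\dots,y_q\in\xi_n^x\big].$$

Condition on the first confined open path to each $(y_i,n)$. Every point of $\xi_n^x$ is reached from a vertex of these paths without using any of their bonds. By Lemma 3.1 (i), the conditional mean of $|\xi_n^x|$ is at most $q(n+1)K$. The assertion follows by induction on $q$. □

**Proof of Theorem 2.3:** The first estimate is contained in Proposition 5.1. Abbreviate $S=S(x,n)$. By Lemma 5.2,

$$P[\xi_n^x\ne\emptyset]\ge(E|\xi_n^x|)^2/E|\xi_n^x|^2\ge c_LS/n.$$

By the Markov property, (2.2) and (5.1),

$$P[\xi_n^x\ne\emptyset]\le E|\xi^x_{\lfloor n/2\rfloor}|\cdot C_L/n\le C_LS/n.$$

For the volume, take an integer $q\ge1+\nu/2$. Lemma 5.2 and (5.1) give $E|\xi_t^x|^q\le Cn^{q-1}S$ for all $t\le n$. By Markov's and Minkowski's inequalities,

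$$P\big[|\mathcal C^x|\ge n^2\big]\le P[\xi_n^x\neq\emptyset]+n^{-2q}E\Big(\sum_{t<n}|\xi_t^x|\Big)^q\le C_LS/n.$$

Conversely, $Y=\sum_{n\le t<2n}|\xi_t^x|$ satisfies

$$EY\ge c_LnS,\qquad EY^2\le Cn^3S,\qquad P[Y>0]\le C_LS/n.$$

So $E[Y;Y\ge an^2]\ge EY/2$ for a small constant $a=a(d,\kappa,L)$. By the Cauchy–Schwarz inequality, $P[Y\ge an^2]\ge c_LS/n$. Replacing $n$ by $\lceil n/\sqrt a\,\rceil$ and using (5.1) completes the proof. □

## 6. Proof of the near-critical results

To produce an infinite confined path, we use pieces whose displacements lie in the cone $\Gamma$ of (7.1). Let $p=p_c+\varepsilon$. By Lemma 3.1 (ii),

$$\tau_{p,n}\le e^{\varepsilon n}\tau_n.\tag{6.1}$$

Given constants $R$ and $R'$, put $N=\lceil R/\varepsilon\rceil$ and $r=R'\sqrt N$. A *link* is a path of length $N$ which has its displacement in $\Gamma$ and stays within distance $r$ of its starting point. Let $A(z)$ be the $P_p$-probability of an open link from $(0,0)$ to $(z,N)$, and put $\Lambda=\|A\|_1$.

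**Lemma 6.1:** *There are $R$ and $R'$, depending only on $d$ and $\kappa$, such that for large $L$ and $\varepsilon\le c_L$,*

$$4\le\Lambda\le C,\qquad\|A^{*j}\|_\infty\le C_L\Lambda^j(jN)^{-d/2}\quad(j\ge1).$$

**Proof:** We estimate the number of pivotal bonds as in [AN84]. Let $p'\in[p_c,p]$, and write $\tau_{p',n}(\Gamma)=\sum_{z\in\Gamma}\tau_{p',n}(z)$. By Russo's formula,

$$p'\frac d{dp'}\tau_{p',N}(\Gamma)=\sum_{z\in\Gamma}\sum_{\mathbf b}P_{p'}\big[\mathbf b\text{ is open and pivotal for }(0,0)\to(z,N)\big].$$

Each summand is the probability of an open path through $\mathbf b$, minus the probability that there is such a path and also an open path avoiding $\mathbf b$.

Since $\Gamma+\Gamma\subset\Gamma$, the first terms add up to at least

$$\sum_{t<N}\tau_t(\Gamma)\,D(\Gamma)\,\tau_{N-1-t}(\Gamma).$$

By the central limit theorem and $\|\tau_t\|_1\ge1$, this is at least $c_0N$ for large $L$ and $N\ge C_L$. Here $c_0$ depends only on $d$ and $\kappa$, because the limit law is isotropic.

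In the second terms, take the last common vertex of the two paths before $\mathbf b$ and the first one after $\mathbf b$. Between these vertices the paths are disjoint. If the two vertices are $\ell$ time units apart, bound the bypass by $\|\tau_{p',\ell}\|_\infty$ and sum along the path through $\mathbf b$. By the BK inequality, (2.1) and (6.1), the second terms add up to at most

$$C_RN\sum_\ell\ell\cdot\lambda\ell^{-d/2}\le C_R\lambda N.$$

Hence, for $L$ large depending on $R$, the derivative is at least $c_1N$, where $c_1=c_0/(2K+2)$. We fix $R=5/c_1$ and obtain $\tau_{p,N}(\Gamma)\ge5$. By Lemmas 3.1 (ii) and 3.4, the requirement of staying within distance $r$ costs at most $C/R'$. So $\Lambda\ge4$ for large $R'$. The bound $\Lambda\le C$ follows from (6.1).

Let $Y_1,Y_2,\dots$ be independent with law $A/\Lambda$ and characteristic function $\psi$. This law is supported by $B(0,r)$ and has atoms of size at most $C\lambda N^{-d/2}$. So it gives mass at most $1/2$ to every slab of width $c\sqrt N$. Consequently, for $|k|\le1/r$,

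$$1-|\psi(k)|^2=E\big[1-\cos k\cdot(Y_1-Y_2)\big]\ge cN|k|^2.$$

Esseen's concentration inequality [Es68] yields

$$\sup_zP\big[Y_1+\dots+Y_j\in B(z,r)\big]\le Cr^d\int_{|k|\le1/r}|\psi(k)|^j\,dk\le Cj^{-d/2}.$$

One more convolution with $A/\Lambda$ gives the last assertion. □

**Proof of Theorem 2.4:** *Supercritical upper bound.* Let $n=\lceil1/\varepsilon\rceil$. By Lemma 3.1 (ii) and Theorem 2.3,

$$P_p\big[|\mathcal C^x|=\infty\big]\le e^{\varepsilon n}P[\xi_n^x\neq\emptyset]\le C_L\,\varepsilon S(x,1/\varepsilon).$$

*Supercritical lower bound.* We apply the second moment method to sequences of links, as is done for single bonds in [CD83]. Choose an integer $N_0$ with $N\le N_0\le C_LN$ and $\eta_L\sqrt{N_0}\ge r+2$. Put $t_j=N_0+jN$. Let $Z_k$ be the number of sequences $(y_0,\dots,y_k)$ such that

- $y_0\in\xi^x_{N_0}$ and $\delta(y_0)\ge\eta_L\sqrt{N_0}$;
- an open link joins $(y_{j-1},t_{j-1})$ to $(y_j,t_j)$ for $1\le j\le k$.

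All these links are confined, because $B(y_0,r)\subset\Omega$ and $\Omega+\Gamma\subset\Omega$. So $Z_k>0$ implies $\xi^x_{t_k}\ne\emptyset$. By independence, Proposition 5.1 and (5.1),

$$E_pZ_k=\Lambda_0\Lambda^k,\qquad\text{where }\Lambda_0:=E_pZ_0\ge c_LS(x,1/\varepsilon).$$

We will show that

$$E_pZ_k^2\le C_LN\Lambda^k\,E_pZ_k.\tag{6.2}$$

Then $P_p[Z_k>0]\ge c_L\Lambda_0/N$ for all $k$, which is the desired bound.

Fix a sequence $(y_j)$. Condition on the first confined open path from $(x,0)$ to $(y_0,t_0)$ and on the first open link in each later step. Let $\omega$ be their concatenation. It suffices to bound the conditional mean of $Z_k$ by $C_LN\Lambda^k$.

Let $(y_j')$ be any sequence counted by $Z_k$, and let $\omega'$ be a corresponding open path. An *excursion* is a maximal time interval on which $\omega'\neq\omega$. Group the indices $j$ with $y_j'\ne y_j$ into *blocks*, according to the excursion containing $t_j$. A block $\{i,\dots,i+l-1\}$ gives rise to

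- an open path from $\omega(t_i-s)$ to $(y_i',t_i)$, for some $1\le s\le N_0$;
- $l-1$ open links;
- unless the block contains $k$, an open path from $(y'_{i+l-1},t_{i+l-1})$ to $\omega(t_{i+l-1}+s')$, for some $1\le s'\le N$.

None of these paths uses a bond of $\omega$, and all of them, over all blocks, occupy time intervals with disjoint interiors. By Lemma 3.1 (i), their conditional probability is at most the product of the unconditional ones.

Now sum over the $y_j'$, $s$ and $s'$. An index outside all blocks contributes the factor $1$. A block of length $l$ containing $k$ contributes at most $C_LN\Lambda^{l-1}$. Any other block of length $l$ contributes at most

$$B_l=\sum_{s,s'=1}^{N_0}\|\tau_{p,s}*A^{*(l-1)}*\tau_{p,s'}\|_\infty.$$

By (2.1) and (6.1), splitting the sum at $t=1/\varepsilon$,

$$B_1\le C\lambda\sum_{t=2}^{2N_0}e^{\varepsilon t}t^{1-d/2}\le C\lambda+C_L\sqrt\varepsilon.$$

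By Lemma 6.1,

$$\sum_{l\ge2}B_l\Lambda^{-l}\le C_LN^{2-d/2}\sum_{l\geq2}(l-1)^{-d/2}\le C_L\sqrt\varepsilon.$$

For large $L$ and small $\varepsilon$ we therefore have

$$\Lambda^{-1}+\sum_{l\ge1}B_l\Lambda^{-l}\le\tfrac12.$$

A block structure on $\{0,\dots,k\}$ is determined by the ordered list of its outside indices and blocks, omitting the block that contains $k$, if any. Hence the conditional mean of $Z_k$ is at most

$$\Lambda^{k+1}(1+C_LN)\sum_{j\ge0}2^{-j}.$$

This proves (6.2).

*Subcritical bounds.* Let $\varepsilon\le1/2$ and $n=\lfloor1/\varepsilon\rfloor$. For $t\le n$, Lemma 3.1 (ii) gives

$$E_{p_c-\varepsilon}|\xi_t^x|\ge(1-\varepsilon)^tE|\xi_t^x|\ge\tfrac14E|\xi_t^x|.$$

The lower bound now follows from Theorem 2.3. By monotonicity in $p$, the Markov property and (2.2),

$$E_{p_c-\varepsilon}|\mathcal C^x|\le\sum_{t<n}E|\xi_t^x|+E|\xi_n^x|\,\chi(p_c-\varepsilon)\le C\sum_{t=1}^nS(x,t)+C_L\,nS(x,n).$$

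Since $S(x,\cdot)$ is decreasing, this is the upper bound. □

**Proof of Corollary 2.5:** Insert $S(0,t)=t^{-\gamma/2}$ into Theorems 2.3 and 2.4. The volume tail for general $k$ follows from the case $k=n^2$ by monotonicity. □

## 7. Appendix: harmonic functions in Lipschitz epigraphs

For $x\in\overline\Omega$ write $d_x=\operatorname{dist}(x,\partial\Omega)$. This is comparable to the height $x\cdot e-\varphi(x^\perp)$. The convex cone

$$\Gamma=\{z:\ z\cdot e\ge2\kappa|z^\perp|\}\tag{7.1}$$

satisfies $\Omega+\Gamma\subset\Omega$, and $d_{x+z}\ge c(d_x+|z|)$ for $z\in\Gamma$. Also, $D(\Gamma)\ge c$ for large $L$.

Every positive harmonic function $v$ on $\Omega$ satisfies $|\nabla^jv(x)|\le C_jv(x)d_x^{-j}$. For $u$ there is a converse, due to Caffarelli ([Ca87], Lemmas 4 and 5; see also [CS05], Chapter 11):

$$\partial_eu(x)\ge c\,u(x)/d_x\qquad(x\in\Omega).\tag{7.2}$$

It is stated there in a neighborhood of a boundary point, with constants depending only on $d$ and $\kappa$. By scaling it holds throughout the epigraph.

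**Lemma 7.1:** *There is $\nu=\nu(d,\kappa)$ such that, for $x,y\in\overline\Omega$ and $0<s\le t$,*

$$u(x+se)\le u(x+te)\le(t/s)^\nu u(x+se),\tag{7.3}$$

$$u(y+se)\le C(1+|y-x|/s)^\nu u(x+se).\tag{7.4}$$

*If $s\ge1$ and $\delta(y)\ge\eta s$, then $u(y+se)\le C_\eta\varrho(y)$.*

**Proof:** We have $0\le\frac d{ds}\log u(x+se)\le C/(d_x+s)$. Integrating gives (7.3) and the last assertion. For (7.4), put $t=(2+\kappa)(s+|y-x|)$. The segment from $x+te$ to $y+te$ has length at most $t$ and distance at least $ct$ from $\partial\Omega$. So $u(y+te)\le Cu(x+te)$, and (7.3) applies. □

**Lemma 7.2:** *There are functions $f_\pm$ satisfying (4.1)–(4.3), with constants independent of $L$.*

**Proof:** By (7.2) and the gradient bound, there is a basis $e_1,\dots,e_d$ of unit vectors close to $e$ such that $v_i:=\partial_{e_i}u\asymp u/d_x$. Its condition number, and all constants in this proof, depend only on $d$ and $\kappa$. The $v_i$ are positive and harmonic. Put

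$$w=\sum_{i=1}^d\sqrt{uv_i}.$$

Then $w\asymp ud_x^{-1/2}$ and $|\nabla^jw|\le C_jud_x^{-j-1/2}$.

Let $G$ be the Hessian matrix of $\log u$. Since $u$ and $v_i$ are harmonic,

$$-\Delta\sqrt{uv_i}=\tfrac14\sqrt{uv_i}\,\big|\nabla\log(v_i/u)\big|^2=\tfrac14\sqrt{uv_i}\,(u/v_i)^2|Ge_i|^2.$$

Moreover, $\operatorname{tr}G=-|\nabla u|^2/u^2\le-cd_x^{-2}$. Hence $\sum_i|Ge_i|^2\ge cd_x^{-4}$, and so

$$-\Delta w\ge cud_x^{-5/2}.$$

The covariance matrix of $D$ is $\sigma^2$ times the identity, with $1/3\le\sigma^2\le1$. By Taylor's formula there is $R_0\ge2\sqrt d$ such that, wherever $d_x\ge R_0$,

$$w-D*w\ge cud_x^{-5/2},\qquad|D*u-u|\le Cud_x^{-3}\le\tfrac12(w-D*w).\tag{7.5}$$

Let $W$ be the closed $\sqrt d$-neighborhood of $\overline\Omega$. Choose $R\ge1$ so that all points of $W+Re$ lie in $\Omega$ at distance at least $R_0$ from $\partial\Omega$. If $y\in W\setminus\overline\Omega$, then $d_{y+Re}\le R$. So there is $a\ge1$ such that $u\le aw$ at all these points $y+Re$. On $W$ define

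$$f_+(x)=(u+w)(x+Re),\qquad f_-(x)=(u-aw)(x+Re).$$

For $x\in\overline\Omega$ we have $u(x+Re)\asymp\varrho(x)$ and $d_{x+Re}\asymp\delta(x)$. This gives (4.1). Since $w/u\asymp d_x^{-1/2}$, it also gives (4.2).

Finally, $f_+\ge0$ and $f_-\le0$ on $W\setminus\overline\Omega$. Therefore $Qf_+\le D*f_+$ and $Qf_-\ge D*f_-$ on $V$, and (4.3) follows from (7.5). □
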